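\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\sF{{\mathcal F}}
\def\1{{\bf 1}}
\def\eps{\varepsilon}
\def\oF{{\overline F}}
\def\wt{\widetilde}
\def\wh{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title[Scaling limit for one-dimensional DLA]{Scaling limit for one-dimensional diffusion-limited aggregation with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove a scaling limit for diffusion-limited aggregation on $\Z$ generated by a symmetric random walk whose steps have a regularly varying tail of index $-\alpha$, for every $\alpha\in[2,3)$. The rescaled aggregate, its counting measure and its harmonic measure converge jointly in distribution. The limit depends only on $\alpha$, and the limiting aggregate is a random Cantor set of dimension $(\alpha-1)/2$. For this range of $\alpha$, this answers a question of Amir, Angel, Benjamini and Kozma in each of the three topologies they proposed.

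The limit is described by a self-interacting pure jump process whose jump kernel is a singular potential of its own occupation measure. The main difficulty is uniqueness in law: the process is not monotone in its past, and its jumps influence one another on all scales. We resolve this by finding a seminorm on perturbations of the past, a total variation along the projective line, whose expectation is not increased by the dynamics.

The examples include walks of infinite variance with tail $cr^{-2}$, for which the $n$-particle aggregate lives on the scale $n^2/(4\log n)$ whatever the value of $c$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Diffusion-limited aggregation (DLA) was introduced by Witten and Sander \cite{WS81} as a model of fractal growth. Particles are released one at a time from infinity, and each performs a random walk until it sticks to the cluster formed by its predecessors. Rigorous results on the geometry of the cluster remain scarce; see \cite{Kes87, DJ26} and the literature discussed in the latter paper.

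Amir, Angel, Benjamini and Kozma \cite{AABK} introduced a version of DLA on $\Z$ in which the walk has long jumps and a particle is frozen at the site from which it tries to jump onto the cluster. Let $A_n$ be the aggregate after $n$ steps, and suppose that a step of the walk has length $k$ with probability asymptotic to $ck^{-1-\alpha}$. They proved that $\diam A_n$ grows linearly if $\alpha>3$, equals $n^{2/(\alpha-1)+o(1)}$ if $2<\alpha\le 3$, and equals $n^{2+o(1)}$ if $1<\alpha<2$. Transient walks were studied in \cite{AAK}. Amir \cite{Am17} found a renewal structure for $\alpha>3$ and deduced that $\diam A_n/n$ converges. For $2<\alpha<3$, he showed that there are only finitely many renewal times, and that $\bigcup_kA_k$ has $r^{(\alpha-1)/2+o(1)}$ points in $[-r,r]$.

For $2<\alpha<3$, these results identify exponents but no limit law. It is asked in \cite[Section 1]{AABK} whether $A_n$ has a scaling limit, and three interpretations are suggested there: convergence in the Hausdorff metric, weak convergence of the uniform measure on the aggregate, and weak convergence of its harmonic measure. In this paper, we prove all three for every $\alpha\in[2,3)$, and we characterize the limit.

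On large scales, almost all particles settle near the two extreme points of the aggregate, which we call its tips. The tips advance by long jumps, at a rate determined by the mass they have left behind. This suggests a martingale problem for the limit, and the heart of the matter is that this problem has only one solution. The jumps of a given size determine how sparse the aggregate is, and hence the rate of larger jumps, so microscopic details could in principle be passed up through all scales. If the interaction is regularized at scale $\eps$, the constants in Gronwall's inequality blow up as $\eps\to0$. There is no evident comparison principle either: moving an old particle to the right helps the right tip to reach a given site, whereas moving the tip itself to the right screens that site. We show that, for a suitable seminorm on perturbations, the error created by screening is always paid for by the error that a jump erases. This gives a gradient estimate which does not depend on $\eps$.

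Let us define the model precisely. Let $X=(X_k)_{k\ge0}$ be a random walk on $\Z$ with step $\xi$, and write $\P_z$ for its law when $X_0=z$. Put
\[
p(x):=\P(\xi=x),\qquad \oF(r):=\P(\xi>r),\qquad \sigma^2(r):=\E[\xi^2;|\xi|\le r].
\]
Our only hypothesis is the following.

\medskip
\noindent{\bf (A)} The law of $\xi$ is symmetric, its support generates $\Z$, and $\oF$ is regularly varying at infinity with index $-\alpha$ for some $\alpha\in[2,3)$.
\medskip

Under {\bf (A)}, the walk is recurrent and $\sigma^2$ is slowly varying. We set
\[
\gamma:=(\alpha-1)/2\in[1/2,1)
\]
and fix a sequence $b_n\to\infty$ such that
\begin{equation}\label{e:bn}
\lim_{n\to\infty}\alpha n^2\,\frac{b_n\oF(b_n)}{\sigma^2(b_n)}=1.
\end{equation}
Such a sequence exists and is regularly varying with index $1/\gamma$.

For a finite non-empty set $A\subset\Z$, let $\tau_A:=\min\{k\ge0:X_k\in A\}$. The \emph{gluing measure} of $A$ is
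\[
\Gamma_A(x,c):=\lim_{z\to+\infty}\tfrac12(\P_z+\P_{-z})(X_{\tau_A-1}=x,\ X_{\tau_A}=c),\qquad x\in\Z,\ c\in A.
\]
By \cite[Lemma 2.1]{AABK}, the limit exists and is a probability measure. Its marginal $H_A(c):=\sum_x\Gamma_A(x,c)$, which is the limit of the corresponding hitting distributions, is the \emph{harmonic measure} of $A$. The DLA process starts from $x_0=0$. Given the past, with $A_{k-1}=\{x_0,\dots,x_{k-1}\}$, we sample $(x_k,x_{\pi(k)})$ from $\Gamma_{A_{k-1}}$ and put $A_k:=A_{k-1}\cup\{x_k\}$. We call $\pi(k)<k$ the \emph{parent} of $k$. The rescaled aggregate, its tips and its mass are
\[
K^n_t:=b_n^{-1}A_{\lfloor nt\rfloor},\qquad Z^n_t=(L^n_t,R^n_t):=(\min K^n_t,\max K^n_t),\qquad \mu^n_t:=\frac1n\sum_{c\in K^n_t}\delta_c .
\]
We write $H^n_t$ for the image of $H_{A_{\lfloor nt\rfloor}}$ under $c\mapsto c/b_n$.

Next we introduce the limit. Let $Z=(L,R)$ be a c\`adl\`ag path with $Z_0=(0,0)$ such that $R$ and $-L$ are non-decreasing. Define
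\[
K_t=K_t(Z):=\overline{\{L_s,R_s:s\le t\}},\qquad \mu_t=\mu_t(Z):=\frac12\int_0^t(\delta_{L_s}+\delta_{R_s})\,ds,
\]
and, for $y>0$,
\begin{equation}\label{e:J}
J_t(y):=y\int\frac{\mu_t(dc)}{(y+R_t-c)^{1+\alpha}},\qquad J_t(-y):=y\int\frac{\mu_t(dc)}{(y+c-L_t)^{1+\alpha}}.
\end{equation}
Write $Y_s:=\Delta L_s+\Delta R_s$ for the signed jump at time $s$.

\begin{defn}\label{d:tip}
A random path $Z$ as above is called a \emph{tip process of index $\alpha$} if the following hold.

(1) Almost surely, $L_t=\sum_{s\le t}\Delta L_s$ and $R_t=\sum_{s\le t}\Delta R_s$ for all $t$, and $L$ and $R$ never jump at the same time.

(2) For every $\psi\in C_c(\R\setminus\{0\})$, the process
\begin{equation}\label{e:mart}
\sum_{s\le t}\psi(Y_s)-\int_0^t\int_\R\psi(y)J_s(y)\,dy\,ds
\end{equation}
is a martingale in the filtration generated by $Z$. Here $\psi(0):=0$.
\end{defn}

Let $\mathcal K$ be the space of non-empty compact subsets of $\R$ with the Hausdorff metric $d_{\mathcal K}$. Let $\mathcal M$ be the space of finite measures on $\R$ with the bounded Lipschitz metric $d_{\mathcal M}$. Our main result reads as follows.

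\begin{thm}\label{t:main}
Let $\alpha\in[2,3)$.

{\rm (i)} A tip process $Z$ of index $\alpha$ exists and is unique in law.

{\rm (ii)} If {\bf (A)} holds, then $(Z^n_t,K^n_t,\mu^n_t)_{t\ge0}$ converges in distribution to $(Z_t,K_t,\mu_t)_{t\ge0}$ in the Skorokhod $J_1$ topology on $D([0,\infty),\R^2\times\mathcal K\times\mathcal M)$. Jointly with this, for any finite set of times $t$, the harmonic measures $H^n_t$ converge in distribution to $\frac12(\delta_{L_t}+\delta_{R_t})$.

{\rm (iii)} For every $\lambda>0$, the process $(\lambda^{-1/\gamma}Z_{\lambda t})_{t\ge0}$ has the same law as $Z$. For every $t>0$, the set $K_t$ is almost surely a Cantor set whose Hausdorff and Minkowski dimensions both equal $(\alpha-1)/2$, and the law of $R_t-L_t$ has unbounded support.
\end{thm}

\begin{remark}
(i) In particular, $\diam A_n/b_n$ converges in distribution to the strictly positive, non-constant random variable $R_1-L_1$. Hence $A_n$ also has a limit when it is mapped affinely so that its tips are $0$ and $1$. This is the second normalization proposed in \cite{AABK}.

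(ii) No regularity of the individual probabilities $p(x)$ is assumed. Apart from $\alpha$, the walk enters only through $b_n$.

(iii) The endpoint $\alpha=2$ includes walks of finite variance as well as walks of infinite variance; see Section \ref{s:examples}.

(iv) We do not treat $\alpha<2$. Our description of the limit relies on the potential kernel of the walk being regularly varying with index $1$, which fails in that case.
\end{remark}

The paper is arranged as follows. Section \ref{s:prelim} collects the potential theory of the walk. Its main result, Proposition \ref{p:macro}, says that on the scale $b_n$ every finite set looks from infinity like its two tips. In Section \ref{s:tip}, we bound the mass near a tip for an arbitrary tip process, and deduce a bound on its small jumps and the dimension of its range.

Section \ref{s:unique} contains the main new argument. In Subsection \ref{ss:chain}, we introduce a regularized Markov chain and differentiate it with respect to its past. The contraction property of this derivative is proved in Subsection \ref{ss:contraction}. In Subsection \ref{ss:unique}, we compare an arbitrary tip process with the chain by Lindeberg's replacement method. The general strategy of deducing uniqueness for a jump process from a contraction that is uniform in a cutoff goes back at least to Tanaka's work on the Boltzmann equation \cite{Ta78}.

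In Section \ref{s:limit}, we prove tightness, show that every limit point is a tip process, and finish the proof of Theorem \ref{t:main}. Short jumps are controlled there by counting paths, as in \cite{Kes87}. The quantity we estimate is a passage time of the kind studied by Foss, Martin and Schmidt \cite{FMS14}, who, following \cite{HM07}, found the scaling limit of last-passage percolation on the line with independent heavy-tailed weights. Two examples are given in Section \ref{s:examples}.

As for notation, $C$ stands for a positive constant whose value may vary, and the constants $c_1,c_2,\dots$ are local to the proof in which they appear. They may depend on $\alpha$ and on the law of $\xi$. We use Potter's bounds and the uniform convergence theorem for regularly varying functions in the form given in \cite[Theorems 1.5.6 and 1.5.2]{BGT}.

\section{Preliminary results}\label{s:prelim}

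{\it In this section, we assume that {\bf (A)} holds.} We set
\[
a_n:=b_n/\sigma^2(b_n),\qquad \gamma_1:=(1+\gamma)/2\in(\gamma,1),
\]
so that \eqref{e:bn} reads $\alpha n^2a_n\oF(b_n)\to1$.

\subsection{Estimates for the potential kernel}

Let $\phi$ be the characteristic function of $\xi$, and let $G_A(z,x)$ be the expected number of visits to $x$ strictly before $\tau_A$ under $\P_z$. The potential kernel $a$ of the walk satisfies
\begin{equation}\label{e:potential}
a(x)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{1-\cos x\zeta}{1-\phi(\zeta)}\,d\zeta,\qquad G_{\{0\}}(z,x)=a(z)+a(x)-a(z-x);
\end{equation}
see \cite[Sections 28 and 29]{Sp76}. Since $\sigma^2$ is slowly varying, we have $1-\phi(\zeta)\sim\frac12\zeta^2\sigma^2(1/|\zeta|)$ as $\zeta\to0$; see \cite[Section XVII.5]{Fe71}. Moreover, $\phi<1$ on $(0,\pi]$. For $r\ge0$, define
\[
q(r):=\sum_{|x|>r}a(x)p(x).
\]

\begin{lem}\label{l:potential}
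{\rm (i)} For every $M>0$,
\[
\lim_{n\to\infty}\max_{|x|\le Mb_n}\Big|\frac{a(x)}{a_n}-\frac{|x|}{b_n}\Big|=0.
\]
{\rm (ii)} There exists $C>0$ such that, for all large $n$ and all $\eta>0$,
\[
n^2q(\eta b_n)\le C(\eta^{-2\gamma_1}\vee\eta^{-1/2}).
\]
\end{lem}

\begin{proof}
(i) The function $s(r):=2r^2(1-\phi(1/r))$ is positive and continuous on $[1/\pi,\infty)$, and $s(r)\sim\sigma^2(r)$. For $x\ge1$, a change of variables in \eqref{e:potential} gives
\[
\frac{a(x)s(x)}{x}=\frac2\pi\int_0^{\pi x}\frac{1-\cos v}{v^2}\,\frac{s(x)}{s(x/v)}\,dv.
\]
By Potter's bounds, the last ratio is at most $c_1(v^{1/2}\vee v^{-1/2})$. Dominated convergence yields $a(x)\sim|x|/\sigma^2(|x|)$, and (i) follows from the uniform convergence theorem.

(ii) By these asymptotics, $q(0)<\infty$. Summing over the sets $\{2^jr<|x|\le2^{j+1}r\}$ and using Potter's bounds, we find $r_0$ such that $q(r)\le c_2r\oF(r)/\sigma^2(r)$ for $r\ge r_0$. The right-hand side is regularly varying with index $-2\gamma\in(-2\gamma_1,-1/2)$. After enlarging $r_0$, Potter's bounds and \eqref{e:bn} give the claim when $\eta b_n\ge r_0$. If $\eta b_n<r_0$, then $q(\eta b_n)\le q(0)=c_3q(r_0)$, and we apply the claim with $r_0/b_n$ in place of $\eta$.
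\end{proof}

\subsection{Estimates for the gluing measure}

The next lemma is classical potential theory, cf.\ \cite[Section 30]{Sp76} and \cite[Section 2]{AABK}. We include its short proof.

\begin{lem}\label{l:gluing}
For every finite non-empty $A\subset\Z$, we have $\Gamma_A(x,c)=g_A(x)p(x-c)$, where, for all $x\in\Z$ and $c_0\in A$,
\begin{equation}\label{e:gA}
g_A(x)=\sum_{c\in A}H_A(c)\big(a(x-c)-a(c_0-c)\big)\quad\text{and}\quad 0\le g_A(x)\le a(x-c_0).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:potential},
\[
\frac{G_{\{c_0\}}(z,x)+G_{\{c_0\}}(-z,x)}2=a(x-c_0)+\frac1{2\pi}\int_{-\pi}^\pi\cos z\zeta\,\frac{\cos x\zeta-\cos c_0\zeta}{1-\phi(\zeta)}\,d\zeta.
\]
The quotient in the integral is bounded, so the integral tends to $0$ as $z\to\infty$ by the Riemann--Lebesgue lemma. By the strong Markov property,
\[
G_A(z,x)=G_{\{c_0\}}(z,x)-\sum_{c\in A}\P_z(X_{\tau_A}=c)\,G_{\{c_0\}}(c,x).
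\]
Hence $g_A(x):=\lim_{z\to\infty}\frac12(G_A(z,x)+G_A(-z,x))$ exists and equals
\[
a(x-c_0)-\sum_{c\in A}H_A(c)G_{\{c_0\}}(c,x).
\]
Together with \eqref{e:potential}, this gives \eqref{e:gA}. Finally, $\P_z(X_{\tau_A-1}=x,X_{\tau_A}=c)=G_A(z,x)p(x-c)$ for $z\notin A$.
\end{proof}

\begin{prop}\label{p:macro}
Fix $M>0$. For a finite non-empty $A\subset\Z$, write $l:=\min A/b_n$ and $r:=\max A/b_n$. The following hold as $n\to\infty$, uniformly over all $A$ with $r-l\le M$.

{\rm (i)} $g_A(x)/a_n=\dist(x/b_n,[l,r])+o(1)$, uniformly over $x\in\Z$ with $l-M\le x/b_n\le r+M$.

{\rm (ii)} $\sum_cH_A(c)\varphi(c/b_n)=\frac12(\varphi(l)+\varphi(r))+o(1)$ for every $\varphi\in C^2_c(\R)$.
\end{prop}

\begin{proof}
Let $\Phi(s):=\sum_cH_A(c)|s-c/b_n|$. Apply \eqref{e:gA} with $c_0=\min A$ and with $c_0=\max A$. By Lemma \ref{l:potential}(i), for $x$ as in (i),
\begin{equation}\label{e:gPhi}
g_A(x)/a_n=\Phi(x/b_n)-\Phi(l)+o(1)=\Phi(x/b_n)-\Phi(r)+o(1).
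\end{equation}
Since $\Phi(l)+\Phi(r)=r-l$, both $\Phi(l)$ and $\Phi(r)$ equal $(r-l)/2+o(1)$. By convexity, $\Phi\le(r-l)/2+o(1)$ on $[l,r]$. The reverse inequality holds on $[l,r]\cap b_n^{-1}\Z$ by \eqref{e:gPhi} and $g_A\ge0$. It extends to $[l,r]$ because $\Phi$ is affine between lattice points. Outside $[l,r]$, the slope of $\Phi$ is $\pm1$. Therefore
\[
\sup_{s\in\R}\big|\Phi(s)-\tfrac12(|s-l|+|s-r|)\big|=o(1).
\]
Now (i) follows from \eqref{e:gPhi}, and (ii) from the identity $\varphi(c)=\frac12\int|s-c|\varphi''(s)\,ds$.
\end{proof}

\section{Preliminary analysis of tip processes}\label{s:tip}

In this section, $Z$ is an arbitrary tip process of index $\alpha\in[2,3)$. Condition (2) of Definition \ref{d:tip} says that the jump measure of $Z$ has compensator $J_s(y)\,dy\,ds$. Thus, by \cite[Theorem II.1.8]{JS03}, every non-negative predictable function $W$ satisfies
\begin{equation}\label{e:comp}
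\E\sum_{s:\,Y_s\ne0}W(s,Y_s)=\E\int_0^\infty\int_\R W(s,y)J_s(y)\,dy\,ds.
\end{equation}
In particular, $Z$ has no fixed time of discontinuity.

The trivial bound $J_t(y)\le t|y|^{-\alpha}$ is not integrable against $|y|$ near the origin. To do better, we use the fact that long jumps keep the mass near a tip small; compare the upper bound on the diameter in \cite[Section 5]{AABK}.

\begin{lem}\label{l:mass}
There exists $C>0$ such that, for all $t,x>0$,
\begin{gather}
\E\,\mu_t([R_t-x,R_t])+\E\,\mu_t([L_t,L_t+x])\le Cx^\gamma,\label{e:mass}\\
\E\int_\R(|y|\wedge x)J_t(y)\,dy\le Cx^{1-\gamma}.\label{e:small}
\end{gather}
\end{lem}

\begin{proof}
By reflection, it is enough to consider the right tip. Put
\[
M_t:=\mu_t([R_t-x,\infty)),\qquad M^-_t:=\mu_t([R_{t-}-x,\infty)).
\]
The process $M^-$ is predictable and agrees with $M$ except at countably many times. For $s<t$, both $M_t$ and $M_t^-$ are at most $M_s+t-s$. Also, $M_t=0$ whenever $Y_t>x$. Splitting $(s,t]$ at the finitely many jumps larger than $x$, we obtain
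\[
M_t+\sum_{s<v\le t}M^-_v\1_{\{Y_v>x\}}\le M_s+t-s.
\]
By \eqref{e:J},
\[
\int_x^\infty J_v(y)\,dy\ge M_v\int_x^\infty y(2y)^{-1-\alpha}\,dy=c_1x^{-2\gamma}M_v.
\]
Thus \eqref{e:comp} and Jensen's inequality show that $m(t):=\E M_t$ satisfies
\begin{equation}\label{e:riccati}
m(t)\le m(s)+\int_s^t\big(1-c_1x^{-2\gamma}m(v)^2\big)\,dv,\qquad m(0)=0.
\end{equation}
Let $m_*:=c_1^{-1/2}x^\gamma$, and suppose that $m(t)>m_*$ for some $t$. Set $s:=\sup\{v<t:m(v)\le m_*\}$. Since $m(v)-v$ is non-increasing, $m(s)\le m_*$. As $m>m_*$ on $(s,t]$, \eqref{e:riccati} gives $m(t)\le m_*$, a contradiction. This proves \eqref{e:mass}.

Next, by \eqref{e:J} and \eqref{e:mass}, for every $z>0$,
\[
\E\int_z^\infty J_t(y)\,dy\le\E\int(z+R_t-c)^{-2\gamma}\mu_t(dc)\le c_2\sum_{j\ge0}(2^jz)^{-2\gamma}(2^jz)^\gamma=c_3z^{-\gamma}.
\]
Since $\gamma<1$, integration over $z\in(0,x)$ gives \eqref{e:small}.
\end{proof}

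\begin{prop}\label{p:dimension}
For every $t>0$, the set $K_t$ is almost surely a Cantor set of Hausdorff and Minkowski dimension $\gamma$.
\end{prop}

\begin{proof}
By Definition \ref{d:tip}(1), $K_t$ is a Lebesgue null set, and the lengths of the bounded components of its complement are the non-zero numbers $|Y_s|$, $s\le t$. Hence the $x$-neighborhood of $K_t$ has measure at most $2x+\sum_{s\le t}(|Y_s|\wedge2x)$. By \eqref{e:comp} and \eqref{e:small}, the expectation of this quantity is at most $2x+Ctx^{1-\gamma}$. Markov's inequality and the Borel--Cantelli lemma along $x=2^{-j}$ show that the upper Minkowski dimension of $K_t$ is at most $\gamma$.

On the other hand, \eqref{e:mass} gives $\E\int_0^v\1_{\{R_v-R_s\le x\}}\,ds\le2Cx^\gamma$. Consequently,
\[
\E\int_0^t\int_0^v(R_v-R_s)^{-\kappa}\,ds\,dv<\infty\qquad\text{for all }\kappa\in(0,\gamma).
\]
The occupation measure of $R$ on $[0,t]$ therefore has finite $\kappa$-energy. By Frostman's energy criterion, the Hausdorff dimension of $K_t$ is at least $\gamma$.

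Finiteness of the energy also shows that $R$ is strictly increasing, and the same holds for $-L$. Since $Z$ is right-continuous and almost surely continuous at $t$, the set $K_t$ has no isolated points. It is compact and null, hence a Cantor set.
\end{proof}

\section{Uniqueness in law for tip processes}\label{s:unique}

The goal of this section is Theorem \ref{t:unique}. We fix an integer $T\ge1$, dyadic rationals $t_1,\dots,t_m\in(0,T]$ and a function $f\in C^1_b(\R^{2m})$. We shall approximate $\E f(Z_{t_1},\dots,Z_{t_m})$ by numbers which do not depend on the tip process $Z$.

\subsection{A regularized chain and its derivative}\label{ss:chain}

Let $\eps\in(0,1)$ and
\[
u(x):=(\eps+|x|)^{-1-\alpha}.
\]
Let $h$ be a negative power of $2$, so small that all $t_i/h$ are integers and $hT\int_\R|y|u(y)\,dy\le1$. Put $N:=T/h$. For $0\le k\le N$, the set of histories of length $k$ is the closed convex cone
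\[
\Omega_k:=\{\omega=(l_i,r_i)_{0\le i\le k}:\ l_k\le\dots\le l_0\le r_0\le\dots\le r_k\}\subset\R^{2k+2}.
\]
For $\omega\in\Omega_k$, define
\[
U_\omega(x):=\frac h2\sum_{i=0}^k\big(u(x-l_i)+u(x-r_i)\big),\qquad \nu_\omega(x):=\dist(x,[l_k,r_k])\,U_\omega(x).
\]
If $k<N$, then
\begin{equation}\label{e:nu-bound}
\nu_\omega(r_k+y)\vee\nu_\omega(l_k-y)\le Tyu(y)\qquad\text{for } y>0,
\end{equation}
so that $h\int\nu_\omega\le1$. Let $\omega^*\in\Omega_{k+1}$ be obtained from $\omega$ by appending $(l_k,r_k)$, and let $\omega^x$ be obtained by appending $(l_k\wedge x,r_k\vee x)$. The regularized chain has the transition operators
\[
Q_kV(\omega):=V(\omega^*)+h\int_\R\big(V(\omega^x)-V(\omega^*)\big)\nu_\omega(x)\,dx,\qquad 0\le k<N.
\]

A \emph{perturbation} of $\omega\in\Omega_k$ is a vector $v=(\lambda_i,\rho_i)_{0\le i\le k}\in\R^{2k+2}$. We associate with it the function
\[
\theta_{\omega,v}(x):=\frac{h}{2U_\omega(x)}\sum_{i=0}^k\big(\lambda_iu(x-l_i)+\rho_iu(x-r_i)\big).
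\]
This is the average displacement of the parent of a particle glued at $x$. Let $v^*$ be obtained from $v$ by appending $(\lambda_k,\rho_k)$. Let $v^x$ be obtained by appending $(\lambda_k,w(x))$ if $x>r_k$, and $(w(x),\rho_k)$ if $x<l_k$. Here, with subscripts omitted,
\begin{equation}\label{e:w}
w(x):=\theta(x)+\frac1{\nu(x)}\times
\begin{cases}
\displaystyle\int_x^\infty(\theta(z)-\rho_k)U(z)\,dz&\text{if }x>r_k,\\[10pt]
\displaystyle\int_{-\infty}^x(\theta(z)-\lambda_k)U(z)\,dz&\text{if }x<l_k.
\end{cases}
\end{equation}
We lift the chain to pairs $(\omega,v)$ by means of the Markov operators
\[
\wh Q_k\Psi(\omega,v):=\Big(1-h\int_\R\nu_\omega(x)\,dx\Big)\Psi(\omega^*,v^*)+h\int_{\R\setminus[l_k,r_k]}\Psi(\omega^x,v^x)\nu_\omega(x)\,dx.
\]
This lift is the infinitesimal form of the usual quantile coupling of the jump laws.

Let $C^1_b(\Omega_k)$ be the class of bounded continuous functions on $\Omega_k$ that are differentiable in the interior and whose gradient has a bounded continuous extension to $\Omega_k$. For such a function $V$, we write $DV(\omega,v):=\nabla V(\omega)\cdot v$.

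\begin{lem}\label{l:derivative}
If $V\in C^1_b(\Omega_{k+1})$, then $Q_kV\in C^1_b(\Omega_k)$ and $D(Q_kV)=\wh Q_k(DV)$.
\end{lem}

\begin{proof}
Write $r=r_k$ and $\rho=\rho_k$. The jumps to the right contribute $hB(\omega)$ to $Q_kV(\omega)$, where
\[
B(\omega):=\int_0^\infty\big(V(\omega^{r+y})-V(\omega^*)\big)\,y\,U_\omega(r+y)\,dy.
\]
The map $\omega\mapsto U_\omega(r+y)$ is smooth, with gradient bounded by a constant multiple of $(\eps+y)^{-2-\alpha}$. Its derivative in the direction $v$ equals $\Theta'(y)$, where
\[
\Theta(y):=(\rho-\theta(r+y))\,U(r+y).
\]
Together with \eqref{e:nu-bound}, this allows us to differentiate under the integral sign. Thus $B\in C^1_b(\Omega_k)$ and
\begin{align*}
DB(\omega,v)={}&\int_r^\infty\big(DV(\omega^x,v^*)-DV(\omega^*,v^*)\big)\nu(x)\,dx\\
&+\int_0^\infty\big(V(\omega^{r+s})-V(\omega^*)\big)\,s\,\Theta'(s)\,ds.
\end{align*}
In the second integral, write $V(\omega^{r+s})-V(\omega^*)=\int_0^s\partial_{r_{k+1}}V(\omega^{r+y})\,dy$. Fubini's theorem applies because $\int_0^\infty s^2|\Theta'(s)|\,ds<\infty$. By \eqref{e:w},
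\[
\int_y^\infty s\,\Theta'(s)\,ds=-y\Theta(y)-\int_y^\infty\Theta(s)\,ds=(w(r+y)-\rho)\,\nu(r+y).
\]
Hence the second integral equals $\int_r^\infty DV(\omega^x,v^x-v^*)\nu(x)\,dx$, and
\[
DB(\omega,v)=\int_r^\infty\big(DV(\omega^x,v^x)-DV(\omega^*,v^*)\big)\nu(x)\,dx.
\]
The jumps to the left are handled by reflection. Since the derivative of $\omega\mapsto V(\omega^*)$ in the direction $v$ is $DV(\omega^*,v^*)$, the assertion follows.
\end{proof}

\subsection{Contraction property and gradient estimate}\label{ss:contraction}

For $l\le r$, consider the arc of the projective line
\[
I(l,r):=[r,+\infty)\sqcup\{\infty\}\sqcup(-\infty,l].
\]
We order it by traveling to the right from $r$, through $\infty$, to $l$, and we denote this order by $\prec$. For a function $\theta$ on $I=I(l,r)$ and two numbers $\rho,\lambda$, let
\[
\TV_I(\rho,\theta,\lambda):=\sup_{z_1\prec\dots\prec z_j}\Big(|\theta(z_1)-\rho|+\sum_{i=2}^j|\theta(z_i)-\theta(z_{i-1})|+|\lambda-\theta(z_j)|\Big).
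\]
The function $\theta_{\omega,v}$ has the same limit at $+\infty$ and at $-\infty$, namely
\begin{equation}\label{e:mean}
\theta_{\omega,v}(\infty):=\frac1{2(k+1)}\sum_{i=0}^k(\lambda_i+\rho_i).
\end{equation}
We measure a perturbation $v$ of $\omega\in\Omega_k$ by the seminorm
\[
\|v\|_\omega:=\TV_{I(l_k,r_k)}(\rho_k,\theta_{\omega,v},\lambda_k).
\]

A step of the chain moves a tip and then deposits mass at both tips. We first show that the deposit cannot increase the total variation.

\begin{lem}\label{l:deposit}
Let $\omega'\in\Omega_{k+1}$ be obtained from $\omega\in\Omega_k$ by appending $(l,r)$, and let $v'$ be obtained from $v$ by appending $(\lambda,\rho)$. Then
\[
\|v'\|_{\omega'}\le\TV_{I(l,r)}(\rho,\theta_{\omega,v},\lambda).
\]
\end{lem}

\begin{proof}
Write $I=I(l,r)$. For every $c\in[l,r]$,
\[
\Big(\frac{u(x-c)}{u(x-r)}\Big)^{1/(1+\alpha)}=
\begin{cases}
1-(r-c)/(\eps+x-c)&\text{if }x\ge r,\\
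1+(r-c)/(\eps+c-x)&\text{if }x\le l.
\end{cases}
\]
With the value $1$ at $\infty$, this function is non-decreasing along the whole arc $I$.

Let $U$ be a linear combination, with positive coefficients, of functions $u(\cdot-c)$ with $c\in[l,r]$, and let $\theta$ be any function on $I$. Adding an atom at $r$ with displacement $\rho$ replaces $\theta$ by
\[
\wt\theta:=\frac{\theta U+\rho\frac h2u(\cdot-r)}{U+\frac h2u(\cdot-r)}=\rho+\chi\,(\theta-\rho),\qquad\text{where }\ \chi:=\frac{U}{U+\frac h2u(\cdot-r)}.
\]
By the previous paragraph, $\chi:I\to[0,1]$ is non-decreasing. We claim that
\begin{equation}\label{e:one-atom}
\TV_I(\rho,\wt\theta,\lambda)\le\TV_I(\rho,\theta,\lambda).
\end{equation}
Given $z_1\prec\dots\prec z_j$, put $g_i:=\theta(z_i)-\rho$ and $\chi_i:=\chi(z_i)$ for $1\le i\le j$. Also put $g_0=\chi_0:=0$, $g_{j+1}:=\lambda-\rho$ and $\chi_{j+1}:=1$. Then
\[
\chi_ig_i=\sum_{s=1}^{j+1}(g_s-g_{s-1})\,\chi_i\1_{\{i\ge s\}}.
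\]
For each $s$, the sequence $i\mapsto\chi_i\1_{\{i\ge s\}}$ increases from $0$ to $1$, so its total variation is $1$. Hence $\sum_i|\chi_ig_i-\chi_{i-1}g_{i-1}|\le\sum_s|g_s-g_{s-1}|$, which proves \eqref{e:one-atom}.

By reflection, the same inequality holds when an atom with displacement $\lambda$ is added at $l$. These two operations, applied in turn, transform $\theta_{\omega,v}$ into $\theta_{\omega',v'}$.
\end{proof}

A jump to $x$ erases the variation between the old tip and $x$, and creates the new variation $|w(x)-\theta(x)|$. The next result shows that, on average, the second effect never exceeds the first.

\begin{prop}\label{p:contraction}
Let $\mathcal N(\omega,v):=\|v\|_\omega$. Then $\wh Q_k\mathcal N\le\mathcal N$ for all $0\le k<N$.
\end{prop}

\begin{proof}
We may assume that $\|v\|_\omega<\infty$. Write $\theta=\theta_{\omega,v}$, and drop the index $k$ from $l_k,r_k,\lambda_k,\rho_k$. Lemma \ref{l:deposit} gives $\|v^*\|_{\omega^*}\le\|v\|_\omega$. For $x>r$, Lemma \ref{l:deposit} and the definition of $\TV$ give
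\begin{align*}
\|v^x\|_{\omega^x}&\le|w(x)-\theta(x)|+\TV_{I(l,x)}(\theta(x),\theta,\lambda),\\
\|v\|_\omega&\ge|\rho-\theta(x)|+\TV_{I(l,x)}(\theta(x),\theta,\lambda).
\end{align*}
Therefore
\[
\int_r^\infty\big(\|v^x\|_{\omega^x}-\|v\|_\omega\big)\nu(x)\,dx\le\int_r^\infty|w(x)-\theta(x)|\,\nu(x)\,dx-\int_r^\infty|\theta(x)-\rho|\,\nu(x)\,dx.
\]
The last integral is finite because $\theta$ is bounded. By \eqref{e:w} and Fubini's theorem,
\begin{align*}
\int_r^\infty|w(x)-\theta(x)|\,\nu(x)\,dx&\le\int_r^\infty\int_x^\infty|\theta(z)-\rho|\,U(z)\,dz\,dx\\
&=\int_r^\infty|\theta(z)-\rho|\,(z-r)U(z)\,dz=\int_r^\infty|\theta(z)-\rho|\,\nu(z)\,dz.
\end{align*}
So the jumps to the right make a non-positive contribution to $\wh Q_k\mathcal N-\mathcal N$. By reflection, so do the jumps to the left.
\end{proof}

Define $V_N(\omega):=f\big((l_{t_i/h},r_{t_i/h})_{1\le i\le m}\big)$ and $V_k:=Q_kV_{k+1}$ for $0\le k<N$. Then $|V_k|\le\|f\|_\infty$, and $V_k\in C^1_b(\Omega_k)$ by Lemma \ref{l:derivative}.

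\begin{prop}\label{p:gradient}
For all $1\le k\le N$ and $\omega\in\Omega_k$,
\[
|\partial_{l_k}V_k(\omega)|\vee|\partial_{r_k}V_k(\omega)|\le m\,\|\nabla f\|_\infty\big(2+\log(N/k)\big).
\]
\end{prop}

\begin{proof}
Let $v$ be the unit vector in the direction of the coordinate $l_k$ or $r_k$. Its restriction to the indices $i<k$ vanishes, so $\|v\|_\omega\le1$ by Lemma \ref{l:deposit}. Let $(\omega^{(j)},v^{(j)})_{k\le j\le N}$ be the Markov chain with transition operators $\wh Q_j$ started from $(\omega,v)$, and write $v^{(N)}=(\lambda_j,\rho_j)_{j\le N}$. Put
\[
\mathcal N_j:=\|v^{(j)}\|_{\omega^{(j)}},\qquad \vartheta_j:=\theta_{\omega^{(j)},v^{(j)}}(\infty).
\]
Proposition \ref{p:contraction} gives $\E\,\mathcal N_j\le1$. Taking the single point $z_1=\infty$ in the definition of $\TV$, we get
\[
|\rho_j-\vartheta_j|+|\lambda_j-\vartheta_j|\le\mathcal N_j.
\]
By \eqref{e:mean}, $|\vartheta_k|\le1/2$, and $j(\vartheta_j-\vartheta_{j-1})=\frac12(\lambda_j+\rho_j)-\vartheta_j$ for $j>k$. Hence $|\vartheta_j-\vartheta_{j-1}|\le\mathcal N_j/(2j)$. It follows that, for $k\le j\le N$,
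\[
\E(|\lambda_j|+|\rho_j|)\le\E\,\mathcal N_j+2\,\E|\vartheta_j|\le2+\sum_{i=k+1}^j\frac1i\le2+\log(N/k).
\]
For $j<k$, we have $\lambda_j=\rho_j=0$. In particular, every $v^{(j)}$ is integrable. Iterating Lemma \ref{l:derivative}, we obtain $DV_k(\omega,v)=\E\,DV_N(\omega^{(N)},v^{(N)})$, and the desired bound follows.
\end{proof}

\subsection{Comparison with the regularized chain}\label{ss:unique}

\begin{thm}\label{t:unique}
Any two tip processes of the same index $\alpha\in[2,3)$ have the same law.
\end{thm}

\begin{proof}
Let $Z$ be a tip process, and put $\omega_k:=(Z_{ih})_{0\le i\le k}\in\Omega_k$. The number $V_0(0,0)$ depends on $\eps$ and $h$, but not on $Z$. We have
\begin{equation}\label{e:telescope}
\mathcal E(\eps,h):=\E f(Z_{t_1},\dots,Z_{t_m})-V_0(0,0)=\sum_{k=0}^{N-1}\E\big[V_{k+1}(\omega_{k+1})-V_k(\omega_k)\big].
\end{equation}
We will show that
\begin{equation}\label{e:goal}
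\lim_{\eps\to0}\limsup_{h\to0}|\mathcal E(\eps,h)|=0.
\end{equation}

For $z=(l,r)$ with $l\le L_{kh}$ and $r\ge R_{kh}$, and for $y\in\R$, define
\[
F_k(z):=V_{k+1}(\omega_k,z),\qquad \Delta_k(z,y):=F_k\big(l+(y\wedge0),\,r+(y\vee0)\big)-F_k(z).
\]
Let $\Lambda(t):=1+\log(T/t)$. By Proposition \ref{p:gradient}, for all $t\in(kh,(k+1)h]$,
\begin{equation}\label{e:Lip}
|F_k(z)-F_k(z')|\le c_1\Lambda(t)\,(1\wedge|z-z'|),
\end{equation}
where $c_1$ depends only on $f$ and $m$.

The function $F_k$ is of class $C^1$, and $Z$ has finite variation and no continuous part. Hence the increment of $F_k(Z_\cdot)$ over $(kh,(k+1)h]$ is the sum of its jumps. Since $F_k$ is determined by the path up to time $kh$, \eqref{e:comp} yields
\[
\E\big[V_{k+1}(\omega_{k+1})-F_k(Z_{kh})\big]=\E\int_{kh}^{(k+1)h}\int_\R\Delta_k(Z_t,y)J_t(y)\,dy\,dt.
\]
The integral converges absolutely by \eqref{e:Lip} and \eqref{e:small}. For $t\in(kh,(k+1)h]$ and $y>0$, put
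\[
\wt Z_t:=Z_{kh},\qquad \wt J_t(y):=\nu_{\omega_k}(R_{kh}+y),\qquad \wt J_t(-y):=\nu_{\omega_k}(L_{kh}-y).
\]
The relation $V_k=Q_kV_{k+1}$ then reads
\[
V_k(\omega_k)-F_k(Z_{kh})=\int_{kh}^{(k+1)h}\int_\R\Delta_k(\wt Z_t,y)\wt J_t(y)\,dy\,dt.
\]
Substituting these two identities into \eqref{e:telescope} and using \eqref{e:Lip}, we get
\[
|\mathcal E(\eps,h)|\le2c_1\,\E\int_0^T\!\Lambda(t)\int_\R\Big[(1\wedge|y|)\,|J_t(y)-\wt J_t(y)|+(1\wedge|Z_t-\wt Z_t|)\,\wt J_t(y)\Big]dy\,dt.
\]

Let $J^{(\eps)}$ be defined as in \eqref{e:J}, with $y+\eps$ in place of $y$ in the denominators. If $Z$ is continuous at $t$, then $\wt Z_t\to Z_t$ as $h\to0$, and $\wt J_t(y)\to J^{(\eps)}_t(y)$ by convergence of Riemann sums. By \eqref{e:nu-bound}, the expression in square brackets is at most $(1\wedge|y|)J_t(y)+2T|y|u(y)$. In view of \eqref{e:small} and the integrability of $\Lambda$, dominated convergence gives
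\[
\limsup_{h\to0}|\mathcal E(\eps,h)|\le2c_1\,\E\int_0^T\Lambda(t)\int_\R(1\wedge|y|)\big(J_t(y)-J^{(\eps)}_t(y)\big)\,dy\,dt.
\]
The constant $c_1$ does not depend on $\eps$, and $J^{(\eps)}\uparrow J$ as $\eps\downarrow0$. A second application of dominated convergence proves \eqref{e:goal}.

Applying \eqref{e:goal} to two tip processes, we see that their finite-dimensional distributions agree at dyadic times. By right-continuity, their laws coincide.
\end{proof}

\section{Convergence of the aggregates}\label{s:limit}

{\it In this section, we assume that {\bf (A)} holds.} We fix an integer $T\ge1$, take $n$ large, and consider the particles with indices $k\le nT$. Let $\sF_k:=\sigma(x_i,\pi(i):1\le i\le k)$. Denote by
\[
\ell_k:=|x_k-x_{\pi(k)}|/b_n
\]
the rescaled distance from particle $k$ to its parent, and by $y_k$ the signed jump of $Z^n$ at time $k/n$. Note that $|y_k|\le\ell_k$. By Lemma \ref{l:gluing}, for all $j<k$ and $\eta>0$,
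\begin{equation}\label{e:edge}
\P(\pi(k)=j,\ \ell_k>\eta\mid\sF_{k-1})\le q(\eta b_n).
\end{equation}
Hence, by Lemma \ref{l:potential}(ii), the number $B_n(\eta):=\#\{k\le nT:\ell_k>\eta\}$ satisfies
\begin{equation}\label{e:long}
\E B_n(\eta)\le CT^2(\eta^{-2\gamma_1}\vee\eta^{-1/2}).
\end{equation}

\subsection{Tightness}

A set of indices $1\le k_1<\dots<k_m\le nT$ is called a \emph{chain} if $k_{i-1}\le\pi(k_i)$ for $2\le i\le m$. Subsets of chains are chains. Define
\[
S_n(\eta):=\max_{\mathcal C\text{ a chain}}\ \sum_{k\in\mathcal C}(\ell_k\wedge\eta).
\]

\begin{lem}\label{l:chain}
There exists $C>0$ such that $\E S_n(\eta)\le CT\eta^{1-\gamma_1}$ for all $\eta\in(0,1]$ and all large $n$.
\end{lem}

\begin{proof}
Let $W(s)$ be the largest size of a chain all of whose elements satisfy $\ell_k>s$. Then $S_n(\eta)\le\int_0^\eta W(s)\,ds$. For $1\le m\le nT$, the number of integer sequences $0\le j_1<k_1\le j_2<k_2\le\dots\le j_m<k_m\le nT$ is
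\[
\binom{nT+m}{2m}\le\frac{(2nT)^{2m}}{(2m)!}\le\Big(\frac{enT}m\Big)^{2m}.
\]
Put $z:=enT\,q(sb_n)^{1/2}$. Applying \eqref{e:edge} at the times $k_m,\dots,k_1$, we obtain
\[
\P(W(s)\ge m)\le1\wedge(z/m)^{2m}\le1\wedge(z/m)^2.
\]
Thus $\E W(s)\le2z$. By Lemma \ref{l:potential}(ii), $z\le c_1Ts^{-\gamma_1}$ for $s\le1$, and it remains to integrate over $s\in(0,\eta)$.
\end{proof}

\begin{prop}\label{p:tight}
The sequence $(Z^n)$ is tight in $D([0,\infty),\R^2)$, and every limit point satisfies condition {\rm (1)} of Definition \ref{d:tip}.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{e:negligible}
\lim_{\delta\to0}\limsup_{n\to\infty}\E\sum_{k\le nT}|y_k|\1_{\{|y_k|\le\delta\}}=0.
\end{equation}
Fix $\eta\in(0,1]$, and call $k\le nT$ \emph{short} if $y_k>0$ and $\ell_k\le\eta$. Select the largest short index $k$, then the largest short index not exceeding $\pi(k)$, and so on. The selected indices form a chain, and the corresponding intervals $(\pi(k),k]$ cover all short indices. For a selected $k$, we have $x_k=\max A_k$, so
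\[
\sum_{\pi(k)<i\le k}(y_i\vee0)=(x_k-\max A_{\pi(k)})/b_n\le\ell_k\le\eta.
\]
Hence the sum of $y_k$ over all short indices is at most $S_n(\eta)$. The left tip is treated in the same way, and therefore
\[
\sum_{k\le nT}|y_k|\1_{\{|y_k|\le\delta\}}\le2S_n(\eta)+\delta B_n(\eta).
\]
Using Lemma \ref{l:chain} and \eqref{e:long}, and letting $\delta\to0$ and then $\eta\to0$, we get \eqref{e:negligible}.

Let $Z^{n,\delta}$ be obtained from $Z^n$ by keeping only the jumps with $|y_k|>\delta$. By \eqref{e:edge}, the conditional probability of such a jump at any step $k\le nT$ is at most $c_1/n$, where $c_1=c_1(\delta,T)$. So the number of these jumps is tight. The probability that one of them occurs within time $s$ of the origin or of another one is $O(s)$, uniformly in $n$. Their sizes are tight by \eqref{e:long}. Thus $(Z^{n,\delta})_n$ is tight for each $\delta$. By \eqref{e:negligible} and \cite[Lemma VI.3.32]{JS03}, so is $(Z^n)$.

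Let $Z$ be a limit point. By Skorokhod's representation, we may assume that $Z^n\to Z$ almost surely along a subsequence. The initial value, the monotonicity and the absence of common jumps pass to $J_1$ limits. For all but countably many $t<T$ and $\delta>0$, almost surely,
\[
R_t-L_t-\sum_{s\le t}|Y_s|\1_{\{|Y_s|>\delta\}}=\lim_n\sum_{k\le nt}|y_k|\1_{\{|y_k|\le\delta\}}.
\]
By Fatou's lemma and \eqref{e:negligible}, $R-L$ has no continuous part. The same is then true of $R$ and of $L$.
\end{proof}

\subsection{Approximation of the aggregate by its tips}

\begin{prop}\label{p:approx}
As $n\to\infty$,
\[
\sup_{t\le T}\Big(d_{\mathcal K}\big(K^n_t,K_t(Z^n)\big)+d_{\mathcal M}\big(\mu^n_t,\mu_t(Z^n)\big)\Big)\to0\quad\text{in probability}.
\]
\end{prop}

\begin{proof}
Fix $\eta\in(0,1]$ and $M>0$. On the event $\{\diam A_{k-1}\le Mb_n\}$, Proposition \ref{p:macro}(i) shows that $g_{A_{k-1}}=o(a_n)$ uniformly between the two tips. On this event, by Lemma \ref{l:gluing} and \eqref{e:bn},
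\[
\P(\ell_k>\eta,\ y_k=0\mid\sF_{k-1})\le2k\,\oF(\eta b_n)\,o(a_n)=o(1/n),
\]
uniformly in $k\le nT$. Since $R^n_T-L^n_T$ is tight, the following holds with probability tending to one: every particle $k\le nT$ with $\ell_k>\eta$ is a tip of $A_k$.

Assume that this event occurs, and let $k\le nt$. Follow the sequence $k,\pi(k),\pi(\pi(k)),\dots$ up to the first index $j$ such that $j=0$ or $\ell_j>\eta$. The indices visited before $j$ form a chain, so $|x_k-x_j|/b_n\le S_n(\eta)$. Moreover, $x_j/b_n\in K_t(Z^n)$. Since $K_t(Z^n)\subset K^n_t$, we conclude that $d_{\mathcal K}(K^n_t,K_t(Z^n))\le S_n(\eta)$ for all $t\le T$. The assertion about the sets now follows from Lemma \ref{l:chain} by letting $\eta\to0$.

Next, let $\varphi\in C^2_c(\R)$. We have
\[
\frac1n\sum_{1\le k\le nT}\big|\varphi(x_k/b_n)-\varphi(x_{\pi(k)}/b_n)\big|\le T\eta\|\varphi'\|_\infty+\frac2n\|\varphi\|_\infty B_n(\eta),
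\]
so the left-hand side tends to $0$ in probability. Given $\sF_{k-1}$, the law of $x_{\pi(k)}$ is $H_{A_{k-1}}$. Doob's inequality therefore yields
\[
\sup_{t\le T}\Big|\frac1n\sum_{1\le k\le nt}\Big(\varphi(x_{\pi(k)}/b_n)-\int\varphi\,dH^n_{(k-1)/n}\Big)\Big|\to0\quad\text{in }L^2.
\]
Combining these two facts with Proposition \ref{p:macro}(ii), we find that $\int\varphi\,d\mu^n_t-\int\varphi\,d\mu_t(Z^n)\to0$ in probability, uniformly in $t\le T$. Both measures have mass at most $T+1$ and are carried by $[L^n_T,R^n_T]$, whose endpoints are tight. This gives the assertion about the measures.
\end{proof}

The map $z\mapsto(z_t,K_t(z),\mu_t(z))_{t\ge0}$ is continuous for the $J_1$ topologies. Indeed, $K(\cdot)$ commutes with time changes and is Lipschitz for the uniform norm. Furthermore, $J_1$ convergence implies convergence at almost every time, and hence locally uniform convergence of $\mu(\cdot)$. Thus Proposition \ref{p:approx} shows that, along any subsequence,
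\begin{equation}\label{e:joint}
Z^n\Rightarrow Z\quad\text{implies}\quad(Z^n,K^n,\mu^n)\Rightarrow(Z,K(Z),\mu(Z)),
\end{equation}
where $\Rightarrow$ denotes convergence in distribution.

\subsection{Identification of the limit}

\begin{prop}\label{p:identify}
Every limit point of $(Z^n)$ is a tip process of index $\alpha$.
\end{prop}

\begin{proof}
Suppose that $Z^n\Rightarrow Z$ along a subsequence. By Proposition \ref{p:tight}, only condition (2) of Definition \ref{d:tip} has to be checked. By linearity and reflection, we may assume that $\psi\in C_c((0,\infty))$. The process
\[
\mathcal Y^n_t:=\sum_{1\le k\le nt}\big(\psi(y_k)-\E[\psi(y_k)\mid\sF_{k-1}]\big)
\]
is a martingale, and $\sup_n\E(\mathcal Y^n_T)^2<\infty$ by \eqref{e:long}.

Let $\Pi_n:=n^2a_n\sum_{x>0}p(x)\delta_{x/b_n}$. By \eqref{e:bn}, $\Pi_n((s,\infty))\to s^{-\alpha}/\alpha$ for every $s>0$, so $\Pi_n$ converges vaguely on $(0,\infty)$ to $z^{-1-\alpha}dz$. Fix $M>0$, and let $t=k/n\le T$. On the event $\{R^n_t-L^n_t\le M\}$, Lemma \ref{l:gluing} and Proposition \ref{p:macro}(i) give
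\begin{align*}
n\,\E[\psi(y_{k+1})\mid\sF_k]&=n\sum_{c\in A_k}\sum_{x\in\Z}\psi(x/b_n-R^n_t)\,g_{A_k}(x)\,p(x-c)\\
&=\iint\psi(c+z-R^n_t)\,(c+z-R^n_t)\,\Pi_n(dz)\,\mu^n_t(dc)+o(1)\\
&=\int\!\!\int_0^\infty\frac{y\,\psi(y)}{(y+|R^n_t-c|)^{1+\alpha}}\,dy\,\mu^n_t(dc)+o(1).
\end{align*}
The errors are uniform in $k$ and $A_k$. In the last step, this is because the functions $z\mapsto(z-s)\psi(z-s)$, $0\le s\le M$, are equicontinuous and supported in a fixed compact subset of $(0,\infty)$.

The final integral is a continuous function of $(R^n_t,\mu^n_t)$. By \eqref{e:joint} and the tightness of $R^n_T-L^n_T$, the pair $(Z^n,\mathcal Y^n)$ therefore converges to $(Z,\mathcal Y)$, where $\mathcal Y$ is the process \eqref{e:mart}. The convergence is that of finite-dimensional distributions at times outside a countable set. By the $L^2$ bound,
\[
\E\big[(\mathcal Y_t-\mathcal Y_s)\,\Psi(Z_{s_1},\dots,Z_{s_j})\big]=0
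\]
for all such times $s_1,\dots,s_j\le s<t<T$ and all bounded continuous $\Psi$. Right-continuity and the $L^2$ bound extend this to all times. Since $T$ is arbitrary, $\mathcal Y$ is a martingale.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

(i) For each $\alpha\in[2,3)$, the walk with $p(x)$ proportional to $|x|^{-1-\alpha}\1_{\{x\ne0\}}$ satisfies {\bf (A)}. Existence thus follows from Propositions \ref{p:tight} and \ref{p:identify}. Uniqueness is Theorem \ref{t:unique}.

(ii) The same three results show that $Z^n\Rightarrow Z$ along the full sequence, and \eqref{e:joint} gives the joint convergence. For fixed $t$, Proposition \ref{p:macro}(ii) and the tightness of $Z^n_t$ show that
\[
d_{\mathcal M}\big(H^n_t,\tfrac12(\delta_{L^n_t}+\delta_{R^n_t})\big)\to0\quad\text{in probability}.
\]
As $Z$ has no fixed time of discontinuity, the statement about harmonic measures follows.

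(iii) Let $\kappa:=\lambda^{1/\gamma}$ and $Z'_t:=\kappa^{-1}Z_{\lambda t}$. The compensator of the jump measure of $Z'$ has density $\lambda\kappa J_{\lambda t}(\kappa y)$. By \eqref{e:J}, this equals $\lambda^2\kappa^{1-\alpha}J'_t(y)=J'_t(y)$, where $J'$ is the kernel built from $Z'$. So $Z'$ is a tip process, and by (i) it has the law of $Z$. The assertion about $K_t$ is Proposition \ref{p:dimension}. Finally, $J_s(y)>0$ for all $s,y>0$. By \eqref{e:comp}, for every $x$, a jump larger than $x$ occurs before time $t$ with positive probability. \qed

\section{Examples}\label{s:examples}

We conclude by computing the normalization \eqref{e:bn} in two cases.

\subsection{Walks with power tails and finite variance}

Suppose that $\xi$ is symmetric and that $\P(|\xi|=k)\sim ck^{-1-\alpha}$ with $2<\alpha<3$, as in \cite[Theorem 1]{AABK}. Then {\bf (A)} holds and $\oF(r)\sim cr^{-\alpha}/(2\alpha)$. Theorem \ref{t:main} gives
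\[
n^{-2/(\alpha-1)}A_n\ \Rightarrow\ \Big(\frac{c}{2\,\E\xi^2}\Big)^{1/(\alpha-1)}K_1
\]
in the Hausdorff metric. In particular, the factor $n^{o(1)}$ in the estimate of \cite{AABK} for the diameter converges in distribution to a non-degenerate limit.

\subsection{Walks with barely infinite variance}

Suppose that {\bf (A)} holds with $\oF(r)\sim cr^{-2}$. Then $\sigma^2(r)\sim4c\log r$, and \eqref{e:bn} becomes $2b_n\log b_n\sim n^2$. The constant $c$ cancels, and we obtain
\[
\frac{4\log n}{n^2}\,A_n\ \Rightarrow\ K_1,
\]
where $K_1$ is the Cantor set of dimension $1/2$ generated by the tip process of index $2$.

\end{document}
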